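# Closed orbits of geodesible and right-handed vector fields on rational homology spheres

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The subject of this note is Seifert's question about closed orbits, for vector fields that need not preserve any volume. Let $M$ be a closed, connected, oriented 3-manifold with $b_1=0$, and let $v$ be a smooth, nowhere zero vector field on $M$. Suppose that $v$ has no closed orbit. By Kuperberg's theorem [K], this can happen.

The $v$-invariant measures carry a bilinear *linking form*, due to Arnold [A] and Ghys [Gh]. For ergodic probability measures $\mu$ and $\nu$, take long, almost closed orbit segments that are typical for them, with durations $T$ and $T'$. Close these up to loops $\gamma$ and $\gamma'$. Then

$$\mathrm{lk}(\mu,\nu)=\lim \frac{\mathrm{link}(\gamma,\gamma')}{TT'}.\tag{1.1}$$

The main theorem says that this form must have a positive measure in its kernel.

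**Theorem 1**: *If $v$ has no closed orbit, then there is an invariant probability measure $\nu$ such that $\mathrm{lk}(\mu,\nu)=0$ for every invariant measure $\mu$.*

A vector field is *geodesible* when its orbits are geodesics of some Riemannian metric. Equivalently, after a time change, there is a 1-form $\lambda$ with $\lambda(v)=1$ and $d\lambda(v,\cdot)=0$; see [Gl], [Su]. Theorem 1 settles the Seifert conjecture for this class.

**Theorem 2**: *Every smooth geodesible vector field on $S^3$, or on any rational homology 3-sphere, has a closed orbit.*

Reeb vector fields are geodesible, and for them this is Taubes's theorem [T1]. Hutchings and Taubes [HT] found closed orbits for volume preserving geodesible fields on all closed oriented 3-manifolds other than torus bundles. Rechtman [R] obtained related results independently, and she removed the volume hypothesis in the real analytic case. These proofs cut the manifold along invariant tori, which a general smooth geodesible field is not known to have. To my knowledge, the smooth case was open even on $S^3$.

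Ghys calls $v$ *right-handed* when all pairs of invariant probability measures link positively (see [Gh], [FH]). He showed that each closed orbit of such a field bounds a global surface of section. Prasad [P] showed that a closed orbit exists if $v$ preserves a volume. That hypothesis can now be dropped.

**Theorem 3**: *Every smooth right-handed vector field on a rational homology 3-sphere has a closed orbit.*

The method comes from Taubes's note [T2], which proves that an exact, uniquely ergodic, volume preserving field has zero helicity. Taubes perturbs the Seiberg-Witten equations by a large multiple of a 1-form that is not contact, and he follows a min-max value as the multiple grows. Here his estimates give a closed orbit of *controlled length* for a volume preserving approximation to $v$. The control is uniform in the approximation.

Several other ideas are borrowed. The use of a monotone parameter goes back to Struwe [St]. The asymptotics of the min-max value follow Cristofaro-Gardiner, Hutchings and Ramos [CHR], and using such asymptotics to locate an orbit is Irie's idea [I].

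The three theorems are proved in Section 5. Manifolds with $b_1>0$ are not treated.

## 2. The Seiberg-Witten equations

Let $Y$ be an oriented Riemannian rational homology 3-sphere. The metric identifies vectors with 1-forms. Fix a nowhere zero 1-form $\xi_0$, and call a 1-form $\upsilon$ *regular* if $\xi_0\wedge d\upsilon>0$. For such a form, write

$$u=*d\upsilon,\qquad n=u/|u|,\qquad H(\upsilon)=\int_Y\upsilon\wedge d\upsilon .$$

A *closed orbit of* $\upsilon$ means a closed orbit of $n$.

Use the Clifford conventions of [KM], and set $\mathsf c(\xi)=i\,\mathrm{cl}(\xi)$. Define $q(\psi)$ by $\langle\xi,q(\psi)\rangle=\langle\psi,\mathsf c(\xi)\psi\rangle$. Take the $\mathrm{Spin}^c$ structure for which the positive eigenline of $\mathsf c(\xi_0)$ has a unit section $\psi_0$. Let $\nabla_0$ be a spin connection with flat determinant. If $a$ is a real 1-form, then $\nabla_0+ia$ has Dirac operator $D_a=D_0+\mathsf c(a)$. Put $F=da$. For $r\ge1$, the equations are

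$$*F=r(u-q(\psi)),\qquad D_a\psi=0.\tag{2.1}$$

Their solutions are the critical points of

$$\mathfrak a_{r,\upsilon}=\int\upsilon\wedge F-r^{-1}\mathfrak{cs}-\int\langle\psi,D_a\psi\rangle,\qquad \mathfrak{cs}=\tfrac12\int a\wedge da .\tag{2.2}$$

Project $\psi_0$ to the positive eigenline of $\mathsf c(u)$, and rescale it to get a spinor $\psi_\upsilon$ with $q(\psi_\upsilon)=u$. Since $u$ is divergence free, $\langle\psi_\upsilon,D_0\psi_\upsilon\rangle$ is real. Hence there is a unique real 1-form $a_\upsilon$ with $D_{a_\upsilon}\psi_\upsilon=0$. Set $\Theta_\upsilon=da_\upsilon$ and

$$R(\upsilon)=\int\upsilon\wedge\Theta_\upsilon=-\int\langle\psi_\upsilon,D_0\psi_\upsilon\rangle .\tag{2.3}$$

Differentiate $D_{a_\upsilon}\psi_\upsilon=0$ along a path and pair with $\psi_\upsilon$. This gives $\int\dot a_\upsilon\wedge d\upsilon=0$, and therefore

$$\dot R=\int\dot\upsilon\wedge\Theta_\upsilon .\tag{2.4}$$

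Fix $s>0$, and let $p$ range over the disc $|p|\le2s$ in $\mathbb R^2$. A *triple* $S=(\upsilon,\lambda,\eta)$ consists of three 1-forms such that each

$$\upsilon_p=\upsilon+p_1\lambda+p_2\eta$$

is regular and obeys $\lambda\wedge d\upsilon_p>0$. The *Hessian* of $S$ is that of the function $p\mapsto R(\upsilon_p)$. A piecewise smooth path of triples is *increasing* if $\dot\upsilon_p\wedge d\upsilon_p>0$ for all $p$.

**Proposition 2.1**: *Let $S_\pm=(\upsilon_\pm,\lambda_\pm,\eta_\pm)$ be triples with $H((\upsilon_\pm)_p)>0$ for all $p$, and with*

$$H(\upsilon_-+s\eta_-)>H(\upsilon_+).$$

*Given $c_R>0$, there is a number $T$ with the following property. Suppose that $S=(\upsilon,\lambda,\eta)$ lies on an increasing path from $S_-$ to $S_+$ along which the Hessians are bounded by $c_R$. Then some $\upsilon_p$ has a closed orbit $\gamma$ with $\int_\gamma\eta>0$ and $\int_\gamma\lambda\le T$.*

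What matters is that $T$ does not depend on the path.

## 3. Proof of Proposition 2.1

In the next three lemmas, the 1-form in (2.1) ranges over a compact family of regular forms. The symbol $c_0$ denotes a constant that depends only on this family, and it may change from line to line. Write $\psi=\alpha+\beta$, with $\alpha$ and $\beta$ in the positive and negative eigenlines of $\mathsf c(u)$.

**Lemma 3.1**: *A solution of (2.1) obeys $|\psi|\le c_0$ and $|\nabla^jF|=O(r^{1+j/2})$ for each $j\ge0$. Moreover, $*F=wn+\zeta$ with $w\ge0$, and $\mathrm E=1+\int w$ satisfies:*

- $\|\zeta\|_2^2+\|\nabla\psi\|_2^2+r^{-1}\|F\|_2^2+r\|\nabla\beta\|_2^2\le c_0\mathrm E$.
- $|\mathfrak{cs}|\le c_0r^{2/3}\mathrm E^{4/3}$.
- *If $\xi(n)>0$, then $\int\xi\wedge F\ge c^{-1}\mathrm E-c$, with $c$ locally uniform in $\xi$.*

*Proof of Lemma 3.1*: This adapts Lemmas 3.1 and 4.3 of [T2]. Let $\mathsf s$ be the scalar curvature. The Weitzenböck formula gives

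$$\nabla^*\nabla\psi+\tfrac14\mathsf s\,\psi+r|\psi|^2\psi-r\,\mathsf c(u)\psi=0.\tag{3.1}$$

The maximum principle yields $|\psi|^2-|u|\le c_0/r$. Thus $|F|\le c_0r$, and elliptic regularity on balls of radius $r^{-1/2}$ bounds the derivatives of $F$. Pairing (3.1) with $\psi$ gives

$$\|\nabla\psi\|_2^2+r^{-1}\|F\|_2^2\le c_0+\int\langle u,*F\rangle.\tag{3.2}$$

Pairing it with $\beta$ gives $\int(|\nabla\beta|^2+r|u||\beta|^2)\le c_0\int|\beta|(1+|\nabla\psi|)$. Hence

$$r\|\nabla\beta\|_2^2+r^2\|\beta\|_2^2\le c_0(1+\|\nabla\psi\|_2^2).\tag{3.3}$$

Take $w=r(|u|-|\psi|^2)+c_0$. Then $|\zeta|\le c_0(1+r|\beta|)$, so the right side of (3.2) is at most $c_0(\mathrm E+\|\nabla\psi\|_2)$. The first bullet follows, and it implies the third. The second follows from

$$|\mathfrak{cs}|\le c_0\|F\|_{3/2}^2\le c_0\|F\|_1^{2/3}\|F\|_2^{4/3}.\qquad\square$$

**Lemma 3.2**: *Consider a sequence of solutions with $r\to\infty$, with $\mathrm E$ bounded, and with 1-forms converging to $\upsilon$. Along a subsequence, $F-\Theta_\upsilon$ converges as a current to $2\pi\Gamma$. Here $\Gamma$ is a finite, possibly empty, sum of closed orbits of $\upsilon$ with positive integer weights.*

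*Proof of Lemma 3.2*: The argument is by slicing, as for Ginzburg-Landau Jacobians [JS]. By Lemma 3.1, there is a subsequential limit $\mathcal T$. It is closed, and it is the sum of an $L^2$ form and a positive measure directed along $n$.

For each term of the sequence, using its own 1-form, write

$$\alpha=z\psi_\upsilon,\quad b=a-a_\upsilon,\quad \nabla z=dz+ibz,\quad j=\mathrm{Im}(\bar z\nabla z).$$

The integral of $|\nabla z|^2+r(1-|z|^2)^2$ is bounded. The Dirac equation gives

$$\tfrac12\mathrm{cl}(d|z|^2)\psi_\upsilon+\mathsf c(j)\psi_\upsilon=-\bar zD_a\beta .$$

The right side tends to zero in $L^2$, so $j$ tends weakly to zero. Thus $\mathcal T$ is also the limit of the closed forms

$$db-dj=(1-|z|^2)\,db-\mathrm{Im}(\overline{\nabla z}\wedge\nabla z),$$

which are bounded in $L^1$.

Work in a flow box for the limiting field $n$. Given a coordinate rectangle $Q$, let $I(y)$ be the integral of $db-dj$ over the translate $Q+y$. The functions $I$ are locally bounded in $BV$, so they converge in $L^1_{\rm loc}$.

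Outside a set of $y$ of arbitrarily small measure, the integral of $|\nabla z|^2+r(1-|z|^2)^2$ around $\partial(Q+y)$ is bounded. On such boundaries, $|z|\to1$ uniformly, and $b-j/|z|^2=-d\arg z$. It follows that the flux of $\mathcal T$ through almost every translate of $Q$ lies in $2\pi\mathbb Z$.

Suppose that $Q$ contains the flow direction. As $Q$ shrinks, its flux divided by its area converges in $L^2$ to a transverse component of $\mathcal T$. Integrality forces this component to vanish. So $\mathcal T$ is given by an invariant transverse measure, whose values on almost all rectangles lie in $2\pi\mathbb Z$. Such a measure consists of isolated atoms with weights in $2\pi\mathbb Z$. The weights are positive because the singular part of $\mathcal T$ is positive. $\square$

Given a triple, put $X=(\int\lambda\wedge F,\int\eta\wedge F)\in\mathbb R^2$. The min-max will be applied to

$$\mathfrak a=\mathfrak a_{r,\upsilon}+G(X),\tag{3.4}$$

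where $G$ is smooth, is constant outside a compact set, and has $|\nabla G|\le2s$. A critical point of (3.4) solves (2.1) for the form $\upsilon_p$ with $p=\nabla G(X)$.

**Lemma 3.3**: *For each $k$ in an unbounded subset of $(0,\infty)$, one can assign to every functional (3.4) a critical value $\mathfrak v$ with the following properties.*

- *$\mathfrak v$ is at most the largest value of $\mathfrak a$ at a critical point with $\psi=0$.*
- *Along a smooth path $\mathfrak a_\tau$, the change in $\mathfrak v$ lies between $\int\min\partial_\tau\mathfrak a_\tau\,d\tau$ and $\int\max\partial_\tau\mathfrak a_\tau\,d\tau$. The extrema are taken over the critical points that obey*

$$|\mathfrak{cs}-k|\le c_0r^{31/16},\quad\text{or}\quad\psi=0\ \text{ and }\ \mathfrak{cs}\le k+c_0r^{31/16}.\tag{3.5}$$

*The constant $c_0$ is independent of $k$ and $G$.*

*Proof of Lemma 3.3*: This is the min-max construction of [T1, Sections 3–4]. With spinor $\sqrt{2r}\,\psi$, the function $-r\mathfrak a$ is the Chern-Simons-Dirac functional of [KM], perturbed by an exact 2-form and a cylinder function. Add a small generic perturbation $\mathfrak q$. The irreducible critical points and the boundary-unstable reducible ones then generate a complex that computes $\widehat{HM}_*(Y;\mathbb Z/2)$.

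Since $b_1=0$, the map $p_*:\widehat{HM}_*\to\overline{HM}_*$ is nonzero in a set of degrees that is unbounded below [KM, Sections 3 and 35]. Fix a class of degree $-k/2\pi^2$ with nonzero image. Let $\ell$ be the least level such that the generators at or below that level carry the class, and set $\mathfrak v=-\ell/r$. The differential and $p_*$ count trajectories, along which $-r\mathfrak a$ does not increase. This gives the first bullet.

By the energy identity, a continuation map between nearby functionals raises levels by at most a constant times the change in parameters. The terms linear in $F$ are covered, because the same identity bounds $\|F\|_2$ on the part of the cylinder where the functional varies. So $\mathfrak v$ is locally Lipschitz in the parameters and in $\mathfrak q$, and it extends to $\mathfrak q=0$.

Given a path, take $\mathfrak q$ generic for it. For almost every $\tau$, the critical points are nondegenerate. Near such a $\tau$, the function $\mathfrak v$ is a continuous selection from finitely many smooth branches of critical values in the chosen degree. Hence, almost everywhere, $d\mathfrak v/d\tau$ equals $\partial_\tau\mathfrak a_\tau$ at a generator of that degree. Let $\mathfrak q\to0$ and use compactness of the solution sets. It remains to check (3.5) for the limits of these generators.

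Taubes's spectral flow estimate ([T1, Proposition 5.5], [T3]) states the following. If $|\nabla^jF|=O(r^{1+j/2})$, then the contribution of $D_a$ to the degree is $-\mathfrak{cs}/2\pi^2+O(r^{31/16})$.

The extended Hessian differs from the direct sum of $D_a$ and a fixed operator by a term of norm $O(r^{1/2})$ and a term of rank at most 2. This direct sum has $O(r^{3/2})$ eigenvalues of size $O(r^{1/2})$, by the Weitzenböck formula and heat kernel domination. So an irreducible generator has degree $-\mathfrak{cs}/2\pi^2+O(r^{31/16})$. The same expression bounds the degree of a boundary-unstable reducible generator from above. This is (3.5). $\square$

*Proof of Proposition 2.1*: The proof has three parts.

*Part 1: The choice of $G$.* Fix a compactly supported $\chi:[0,\infty)\to[0,1]$ that equals 1 on $[0,1]$ and obeys $|t\chi'(t)|\le1$. For large $L$, put

$$g_L(Z)=sZ_2\,\chi(|Z|/L),\qquad Z\in\mathbb R^2 .$$

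Then $|\nabla g_L|\le2s$ and $|\nabla^2g_L|=O(1/L)$.

Let $g=\tau g_L$ with $\tau\in[0,1]$, and abbreviate $R(\upsilon_p)$ to $R(p)$. Define $G$ parametrically by

$$p=\nabla g(Z),\qquad X=Z+\nabla R(p),\qquad G(X)=g(Z)+p\cdot\nabla R(p)-R(p).$$

The map $Z\mapsto X$ is a diffeomorphism once $L$ is large compared with $c_R$. Differentiation shows that $\nabla G(X)=p$. By (2.4), a critical point has

$$Z=\Big(\int\lambda\wedge(F-\Theta_{\upsilon_p}),\ \int\eta\wedge(F-\Theta_{\upsilon_p})\Big).\tag{3.6}$$

Note that $G(X)$ is the stationary value in $(Z,p)$ of $g(Z)+p\cdot(X-Z)-R(p)$. So if $r$, $S$ and $g$ vary, the derivative of the functional at a critical point is

$$\dot{\mathfrak a}=\frac{\dot r}{r^2}\,\mathfrak{cs}+\int\dot\upsilon_p\wedge(F-\Theta_{\upsilon_p})+\dot g(Z).\tag{3.7}$$

Write $\mathfrak v(r,S,g)$ for the min-max value.

*Part 2: The two ends.* Let $r_1=k^{16/31}$, and take $L$ to be a large multiple of $r_1$. The claim is that, as $k\to\infty$ and uniformly in $r\ge r_1$,

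$$\begin{aligned}\mathfrak v(r,S_-,g_L)&\ge\sqrt{2kH(\upsilon_-+s\eta_-)}-o(\sqrt k),\\ \mathfrak v(r,S_+,0)&\le\sqrt{2kH(\upsilon_+)}+o(\sqrt k).\end{aligned}\tag{3.8}$$

In either case, replace $\upsilon$ by $\upsilon+t\lambda$ with $|t|$ small. Suppose first that $r\le r_1$. Then every critical point has $|Z|\le L$, so $p=(0,s)$ in the first case and $p=0$ in the second. Let $H$ be the value of $H(\cdot)$ on the corresponding form, and put $r_0=(2k/H)^{1/2}$. The only reducible critical point has $\mathfrak{cs}=r^2H/2$ and $\mathfrak a=rH/2+O(1)$. So (3.5) gives

$$\mathfrak{cs}\ge\tfrac12r^2H-c_0r^{31/16}\quad(r\le r_0),\qquad|\mathfrak{cs}-k|\le c_0r^{31/16}\quad(r_0\le r\le r_1).$$

The critical values at $r=1$ are bounded. Integrate (3.7) up to $r_0$, and use the first bullet of Lemma 3.3 for the opposite inequality. The result is $\mathfrak v=r_0H/2+O(r_0^{15/16})$ at $r=r_0$. Continuing to $r=r_1$ gives

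$$\mathfrak v=\sqrt{2kH}+O(k^{15/31}).\tag{3.9}$$

Now suppose that $r\ge r_1$. Reducible solutions have $\mathfrak{cs}>0$, so (3.5) gives $|\mathfrak{cs}|\le c_0r^{31/16}$. Interpolation with Lemma 3.1 yields

$$|\mathfrak{cs}|\le c_0r^{63/64}\,\mathrm E.$$

This is the analogue of (4.5) in [T2]. It allows a very small motion in the direction of $\lambda$ to outweigh the growth of $r$. Indeed, take $t=-r^{-1/100}$. By (3.7) and the last bullet of Lemma 3.1,

$$\frac{d\mathfrak a}{dr}\ge-c_0r^{-65/64}\,\mathrm E+r^{-101/100}(c_0^{-1}\mathrm E-c_0)\ge-c_0r^{-101/100}$$

when $k$ is large. At the final value of $r$, move $t$ up to 0. Altogether, $\mathfrak v$ drops by at most $c_0$ from the value in (3.9). This proves the first line of (3.8). The choice $t=r^{-1/100}$ proves the second.

*Part 3: The orbit.* Fix $k$ and $L$ so large that the lower bound in (3.8) exceeds the upper bound by 2, and so that Part 1 applies. These choices depend only on $S_\pm$, $s$ and $c_R$.

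Now fix the increasing path. Along it, the middle term of (3.7) is at least $-o(1)$ as $r\to\infty$, uniformly over critical points. For if $\mathrm E\to\infty$, this term diverges to $+\infty$ by Lemma 3.1. If $\mathrm E$ stays bounded, its limit points have the form $2\pi\int_\Gamma\dot\upsilon_p\ge0$ by Lemma 3.2. Hence, for large $r$,

$$\mathfrak v(r,S,g_L)-\mathfrak v(r,S,0)\ge\mathfrak v(r,S_-,g_L)-\mathfrak v(r,S_+,0)-1\ge1 .$$

Apply (3.7) to the path $g=\tau g_L$. For each large $r$, it supplies a critical point with $g_L(Z)\ge1$. Thus $Z_2\ge1/s$, and $|Z|$ is at most a fixed multiple of $L$. By (3.6) and Lemma 3.1, $\mathrm E$ is bounded as $r\to\infty$. Lemma 3.2 then gives a sum of orbits $\Gamma$ with $\int_\Gamma\eta>0$, and with $\int_\Gamma\lambda$ at most a fixed multiple of $L$. One of its components is the required orbit. $\square$

## 4. Input for Proposition 2.1

Return to $M$ and $v$, and assume that $v$ has no closed orbit. Choose a metric with $|v|=1$ and volume form $\Omega$. The first lemma replaces an invariant measure by a superposition of flux tubes, with radius $e$ and internal twist $\kappa$. The twist makes the result monotone in $e$. The total variation of a signed measure is denoted by $\|\nu\|$.

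**Lemma 4.1**: *There are a constant $K$ and a function $\varsigma(e)$, tending to zero with $e$, such that the following holds. For small $e>0$, for $|\kappa|\le K$, and for each signed invariant measure $\nu$, there is a smooth 1-form $\Lambda=\Lambda_e^\kappa(\nu)$, linear in $\nu$ and smooth in $(e,\kappa)$. Write $B=*d\Lambda=\rho v+B^\perp$, and let $d_\nu$ be the distance to the support of $\nu$.*

- *$B$ vanishes where $d_\nu>e$. It converges weakly to $\nu v$ as $e\to0$, and uniformly if $\nu$ is smooth. Also,*
$$\int(|\rho|+e|\nabla\rho|+|\nabla B^\perp|)\le c_0\|\nu\|.$$
- *If $|\nu|\le\nu'$, then $|\rho(\nu)|\le c_0\rho(\nu')$ and $|B^\perp(\nu)|\le c_0e\rho(\nu')$.*
- *If $e\le e'$, then $\Lambda_e^\kappa-\Lambda_{e'}^{\kappa'}$ vanishes where $d_\nu>e'$. On a unit vector $w$, its absolute value is at most*
$$\varsigma(e')\|\nu\|\Big(1+\frac{|w-v|}{e+d_\nu}\Big).$$
*Moreover, $|\partial_\kappa\Lambda|\le\varsigma(e)\|\nu\|$.*
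- *If $\nu\ge0$, then $|\partial_e\Lambda|\le c_0|B|$, and $\pm(\partial_e\Lambda)(B)\ge0$ when $\kappa=\pm K$.*

*Proof of Lemma 4.1*: Let $f_e(a)=e^{-2}f(|a|/e)$ be a smooth radial probability density on the disc of radius $e$. Lift $v$ to the plane bundle $v^\perp$ by a metric connection, and add $\kappa$ times the generator of the fiber rotations. The resulting field preserves the measure $f_e(a)\,da\,d\nu$, so the two define a closed 1-current. Let $B$ be its push-forward by the exponential map.

In a flow box, $\nu$ is the product of a transverse measure with $dt$, so $B$ is an integral of smooth tubes. Explicitly, the preimage of a point $x$ projects to a disc transverse to $v$, on which $\nu$ induces a measure $\nu_x$. Then

$$B(x)=\int f_e\,J\,W\,d\nu_x .$$

Here $J$ is a smooth positive Jacobian, and $W$ is the image of the lifted field. Let $U$ be the image of the radial field. Parametrize the disc by $a\in v_x^\perp$. To first order,

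$$U_a=a,\qquad W_a=v+(A_x+\kappa i)a,\tag{4.1}$$

where $A_x$ is a bounded linear map independent of $\kappa$. The first two bullets follow.

The radial dilations commute with the lifted field. So Cartan's formula gives $\partial_e(*B)=d\theta_e^\kappa$, where

$$\theta_e^\kappa=e^{-1}\int f_eJ\,\Omega(U,W,\cdot)\,d\nu_x=\theta_e^0+\kappa\theta_e'.$$

Take $\Lambda^0_e$ to be the coexact primitive of $*B$ at one fixed scale, and extend it by $\partial_e\Lambda_e^0=\theta_e^0$. Then put $\Lambda_e^\kappa=\Lambda_e^0+\kappa\int_0^e\theta'_t\,dt$. The last integral is a smooth form, since its kernel is a smooth multiple of $\int_{|a|/e}^1tf(t)\,dt$. It is bounded by $c_0|\nu|_x\{|a|\le e\}$.

By (4.1), $|\Omega(U,W,w)|\le c_0|a|(|a|+|w-v|)$. Therefore

$$\int_e^{e'}|\theta_t^\kappa(w)|\,dt\le c_0\int_{|a|\le e'}\frac{|a|(|a|+|w-v|)}{\max(e,|a|)^2}\,d|\nu|_x .\tag{4.2}$$

As there is no closed orbit, the least return time to a transverse disc tends uniformly to infinity as its radius shrinks. The transverse measure of the disc is at most $\|\nu\|$ divided by this time. This gives the third bullet.

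For the last bullet, put $m=f_eJ\nu_x$ and symmetrize:

$$\theta_e^\kappa(B)=\frac1{2e}\iint\Omega(U_a-U_b,\,W_a,\,W_b-W_a)\,dm(a)\,dm(b).$$

By (4.1), the integrand differs from $\kappa|a-b|^2$ by at most $(|A_x|+O(e))|a-b|^2$. So any $K>\sup|A_x|$ will do. $\square$

The third bullet shows that

$$\mathrm{lk}(\mu,\nu)=\lim_{e\to0}\int\Lambda_e^0(\mu)(v)\,d\nu\tag{4.3}$$

exists, uniformly on probability measures. It is thus weakly continuous on them, and $|\mathrm{lk}(\mu,\nu)|\le c_1\|\mu\|\|\nu\|$ for some constant $c_1$.

To see that (4.3) agrees with (1.1), close each orbit segment by a straight segment in a flow box, nearly parallel to $v$. This changes the linking number by $O(T+T')$. Apply the construction above to the loop $\gamma$. Then $\mathrm{link}(\gamma,\gamma')$ differs from $\int_{\gamma'}\Lambda_e^0(\gamma)$ by $\int_0^e\int_{\gamma'}\theta^0_t(\gamma)\,dt$.

For two strands that are straight in a flow box, the integrand along $\gamma'$ is at most $c_0(1+|\det(x-y,\dot\gamma,\dot\gamma')|/|x-y|^2)$. The determinant is constant along the strands, and the integral is bounded by $c_0$. By the bound on return times, the number of pairs of unit strands within distance $e$ is $o(1)TT'+O(T+T')$, where $o(1)\to0$ with $e$. Dividing by $TT'$ identifies the two definitions.

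The remaining input is topological. Three standard facts are used.

*Averaging.* Suppose that $\int\xi(v)\,d\nu>c$ for all invariant probability measures on a compact invariant set. Averaging $\xi(v)$ along the flow shows that $\xi(v)>c$ on that set after an exact form is added to $\xi$.

*Tubes.* An immersed loop carries a divergence free field that is supported near it, is nonzero on it, and has direction as close as desired to that of the loop. Sums of such fields will be called *sums of tubes*.

*Conley's theorem.* There is a smooth function $h$ such that $dh=0$ on the chain recurrent set and $v(h)<0$ elsewhere [FKLZ]. Each chain recurrent point lies on loops whose direction is arbitrarily close to $v$.

A component of a regular level of $h$ separates $M$ and is transverse to $v$. By the Poincaré-Hopf theorem, it is a torus. Call it a *level torus*, and call the closure of either complementary component a *side*.

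Let $P$ be a region bounded by level tori. Let $\varpi$ be a 1-form on $P$ with $\varpi(v)>0$, which is closed near $\partial P$ and has nonzero class on each boundary torus. Then $P$ has an *invariant enlargement* $P^+$, constructed as follows.

Near a boundary torus, write $v=\pm\partial_t$ and $\varpi=d\vartheta+\varpi_0$, with $\varpi_0$ a linear form on the torus. Extend outwards, keeping $v(\vartheta)>0$, until $\vartheta=\pm t$. Let $X_0$ be an irrational linear field with $\varpi_0(X_0)>0$. On one further collar, use the field $\pm\phi(t)\partial_t+(1-\phi(t))X_0$, where $\phi$ falls from 1 and vanishes only at the new boundary. Let $\vartheta(t)$ level off near that boundary. The extended field is tangent to $\partial P^+$, has no closed orbit, and still obeys $\varpi(v)>0$.

**Lemma 4.2**: *Let $P$ be a connected region bounded by a nonempty set of level tori. If $P$ has a closed 1-form that is positive on $v$, then $P\cong T^2\times[0,1]$.*

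*Proof of Lemma 4.2*: The restriction map from $H^1(P;\mathbb R)$ to each boundary torus is nonzero. So the form can be perturbed to have a rational class that is nonzero on each of them. It then fibers $P^+$ over the circle, and the return map of a connected fiber has no periodic point. By Fuller's theorem [F], the fiber has Euler characteristic zero, so it is an annulus. The return map preserves orientation and has Lefschetz number zero. It is therefore isotopic to the identity. $\square$

**Lemma 4.3**: *Let $\sigma$ be a signed invariant measure with $\mathrm{lk}(\sigma,\nu)\ge1$ for all invariant probability measures $\nu$. Suppose that $h$ is not constant. Then there is a side $N$ with the following properties.*

- *The sides $N'\subset\mathrm{int}\,N$ are nested, and each $\overline{N\setminus N'}$ is a copy of $T^2\times[0,1]$.*
- *Their intersection $\mathcal C$ is a compact invariant set of chain recurrent points, and $|\sigma|(N\setminus\mathcal C)\le1/(2c_1)$.*
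- *Some invariant probability measure $\mu$ on $\mathcal C$ has zero class in $H_1(N;\mathbb R)$.*

*Proof of Lemma 4.3*: Suppose that a region $P$ as in Lemma 4.2 has $|\sigma|(P)\le1/(2c_1)$. Then $\sigma-\sigma|_P$ links positively with all invariant probability measures. For small $e$, the form $\Lambda^0_e(\sigma-\sigma|_P)$ is closed on $P$. By averaging and Lemma 4.2, $P$ is a product.

It follows that the infimum $m_0$ of the $|\sigma|$-masses of all sides is at least $1/(2c_1)$. Choose $N$ with mass less than $m_0+1/(2c_1)$. It cannot contain two disjoint sides, and each $N\setminus N'$ has mass less than $1/(2c_1)$. This proves the first bullet and the mass bound.

The set $\mathcal C$ is connected. It meets no level torus, since each side contains a slightly smaller one in its interior. By Sard's theorem, $h$ is constant on $\mathcal C$. Each side is forward or backward invariant, so the same is true of $\mathcal C$. Hence $\mathcal C$ consists of chain recurrent points. Their orbits cross no level torus, so $\mathcal C$ is invariant.

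Suppose that the last bullet fails. The classes of the invariant probability measures on $\mathcal C$ then form a compact convex set that misses zero. By averaging, some closed 1-form on $N$ is positive on $v$ along $\mathcal C$, and hence on some $N'$. This contradicts Lemma 4.2, because $\partial N'$ is connected. $\square$

## 5. Proof of Theorems 1, 2 and 3

Suppose that Theorem 1 is false. By compactness, finitely many of the functions $\mathrm{lk}(\mu,\cdot)$ have no common zero on the convex set of invariant probability measures. A linear combination gives a signed measure $\sigma$ with $\mathrm{lk}(\sigma,\cdot)\ge1$ on this set.

If $h$ is not constant, take $N$, $\mathcal C$ and $\mu$ from Lemma 4.3. Otherwise, take $N=\mathcal C=M$, let $\mu$ be any invariant probability measure, and ignore what is said below about $\partial N$. Put $\sigma_0=\sigma|_{\mathcal C}$, and let $\mathsf d$ be the distance to $\mathcal C$.

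*Step 1: The form $\lambda$.* There is a constant $c_2$ such that, for small $e$, each point with $\mathsf d\le e$ lies on a loop in $N$ that makes an angle less than $c_2e$ with $v$. To get such a loop, take one through the nearest point of $\mathcal C$, and move it by a diffeomorphism that is $O(e)$-close to the identity in $C^1$. Take $c_2$ larger than the constant in Lemma 4.1.

The measure $\sigma'=\sigma-\sigma|_{N\setminus\mathcal C}$ has $\mathrm{lk}(\sigma',\cdot)\ge1/2$. Fix a small $e_1$. Add an exact form to $\Lambda^0_{e_1}(\sigma')$ to obtain a form $\lambda_*$ on $N$ with $\lambda_*(v)>1/3$. It is closed near $\partial N$. After a small closed form is added, its class on $\partial N$ is nonzero. Define

$$\lambda_e^\kappa=\lambda_*+\Lambda_e^\kappa(\sigma_0)-\Lambda_{e_1}^0(\sigma_0).$$

Then $d\lambda_e^\kappa=d\Lambda_e^\kappa(\sigma_0)$ on $N$. Where $\mathsf d>e$, the form $\lambda_e^\kappa$ agrees with a fixed closed form $\lambda_0$ on $N\setminus\mathcal C$.

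Let $e\le e_0\ll e_1$. Call a vector $w$ on $N$ *$e$-admissible* if its angle with $v$ is at most $4c_2\min(e+\mathsf d,e_0)$. If first $e_1$ and then $e_0$ are small enough, Lemma 4.1 gives

$$\lambda_e^\kappa(w)\ge|w|/10\quad\text{for every }e\text{-admissible }w.\tag{5.1}$$

*Step 2: The manifold $Y$.* Form $N^+$ using $\lambda_*$, and fill it with a solid torus $V$ so that the result $Y$ has $b_1=0$. (If $N=M$, take $Y=M$.) Extend $\lambda_*$, and hence $\lambda_0$ and all the $\lambda^\kappa_e$, over $V$. Choose the extension to be a nonzero linear form on each concentric torus, and to be the angle form of the core near the core.

Each point of $V$ lies on a $\lambda_0$-positive loop in $V$. So there is a 1-form $\upsilon_V$ whose curl is a sum of $\lambda_0$-positive tubes in $V$, and such that

$$\lambda_0\wedge d(\upsilon_V+t\lambda_0)>0\quad\text{on }V\cap\operatorname{supp}d\lambda_0,\quad\text{for }|t|\le1.$$

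In fact, every point of $Y\setminus\mathcal C$ lies on a $\lambda_0$-positive loop in $Y\setminus\mathcal C$. For a chain recurrent point of $N\setminus\mathcal C$, use a loop close to $v$. Any other point outside $V$ lies in the region $T^2\times\mathbb R$ swept out by a level torus under the flow on $N^+$. There $\lambda_0=d\vartheta+\varpi_0$, where $v(\vartheta)$ has a positive lower bound. The linear form $\varpi_0$ is nonzero by the first bullet of Lemma 4.3. The level set of $\vartheta$ through the point is then a torus that contains the required loop.

For small $e$, let $b^{(e)}$ be a sum of tubes in $N$ that is within angle $c_2e$ of $v$ and is nonzero on $\{\mathsf d\le e\}$. Let $b_{e_0}$ be a sum of $\lambda_0$-positive tubes that cover the complement of $\{\mathsf d<e_0\}$, plus a large multiple of $b^{(e_0)}$. For $\varepsilon=2^{-j}e_0$, obtain $b_\varepsilon$ from $b_{e_0}$ by adding successively larger multiples of $b^{(e_0/2)},\dots,b^{(\varepsilon)}$.

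Each $b_\varepsilon$ is divergence free and nowhere zero. It is $\varepsilon$-admissible on $\{\mathsf d\le e_0\}$. Elsewhere, $\lambda_0(b_\varepsilon)/|b_\varepsilon|$ has a positive lower bound independent of $\varepsilon$. Write $b_\varepsilon=*d\beta_\varepsilon$.

*Step 3: The triples $S_\pm$.* For measures on $\mathcal C$, regard $\Lambda_e^\kappa$ as a form on $Y$. To do this, choose a primitive on $Y$ at $(e_1,0)$ and keep the differences between the forms as before. Put

$$\upsilon_e^\kappa=\Lambda_e^\kappa(|\sigma_0|+\mu)+\upsilon_V+t_0\lambda_e^\kappa,\qquad\eta_e^\kappa=\pm\Lambda_e^\kappa(\mu).$$

By Lemma 4.1, the pairings $\int\xi\wedge d\xi'$ among $\upsilon_e^\kappa$, $\lambda_e^\kappa$ and $\eta_e^\kappa$ are bounded as $e\to0$. They converge along a sequence of scales, with limits independent of $\kappa$. When $t_0=0$, the limiting pairings of $\lambda$ with $\upsilon$ and with $\eta$ are nonzero, by (5.1). So there is a $t_0$ with $|t_0|<1/4$ for which the limits of $H(\upsilon)$ and $\int\upsilon\wedge d\eta$ are both nonzero.

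The first limit can be made positive by reversing the orientation and negating $\sigma$, $\upsilon_V$ and $t_0$; this leaves the family $\lambda^\kappa_e$ unchanged. The second can be made positive by the choice of sign in $\eta$. Now choose small $s$, $t_1$, $e_0$ and $\delta_0$, in this order, with $e_0$ in the sequence of scales. Define

$$S_\pm=\big(\upsilon_{e_0}^{\pm K}\pm t_1\lambda_{e_0}^{\pm K}+\delta_0\beta_{e_0},\ \lambda_{e_0}^{\pm K},\ \eta_{e_0}^{\pm K}\big).$$

These obey the inequalities on $H$ in Proposition 2.1. Take $\xi_0=\lambda^0_{e_0}$.

*Step 4: The path.* Fix a small $\varepsilon=2^{-j}e_0$, and then a much smaller $\delta>0$. Consider triples of the form

$$(\upsilon_e^\kappa+t\lambda_e^\kappa+\beta,\ \lambda_e^\kappa,\ \eta_e^\kappa).$$

Join $S_-$ to $S_+$ in five stages of unit duration, while $t$ rises at a constant rate from $-t_1$ to $t_1$:

1. Move $\beta$ linearly from $\delta_0\beta_{e_0}$ to $\delta\beta_\varepsilon$.
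2. Shrink $e$ from $e_0$ to $\varepsilon$, with $\kappa=-K$.
3. Raise $\kappa$ from $-K$ to $K$.
4. Expand $e$ from $\varepsilon$ to $e_0$.
5. Move $\beta$ linearly back to $\delta_0\beta_{e_0}$.

The field $u=*d\upsilon_p$ is the sum of three terms: $*d\beta$, a term supported in $V$, and the field $B$ of the measure

$$|\sigma_0|+\mu+(t_0+t+p_1)\sigma_0\pm p_2\mu\ \ge\ \tfrac12(|\sigma_0|+\mu).\tag{5.2}$$

So $u$ is nowhere zero, and it is $e$-admissible on $\{\mathsf d\le e_0\}$. By (5.1) and Step 2, the path consists of triples. Moreover, $\lambda_e^\kappa(n)\ge c_3>0$, with $c_3$ independent of $\varepsilon$, $\delta$ and $\delta_0$.

The path is increasing, because the term $\dot t\,\lambda_e^\kappa(n)$ outweighs any negative contribution to $\dot\upsilon_p(n)$. In stages 1 and 5, that contribution is small because $\delta_0$ and $\delta$ are small. In stage 3, it is $O(\varsigma(\varepsilon))$. In stages 2 and 4, the last bullet of Lemma 4.1, applied to (5.2), gives $\dot e\,(\partial_e\Lambda)(B)\ge0$. What remains is the pairing with $\delta b_\varepsilon$, which contributes at most $c_0\delta\sup|b_\varepsilon|$ after division by $|u|$.

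*Step 5: The Hessians.* The field $u$ depends on $p$ only on $V\cap\operatorname{supp}d\lambda_0$ and on $\{\mathsf d\le e\}$. On the first set, $u$ is bounded in $C^1$ and bounded away from zero. So this set makes a bounded contribution to the Hessian.

On the second set, write $u=\rho(v+y)$ with $y\perp v$. The spinor in (2.3) is $\rho^{1/2}$ times a smooth function of $(x,y)$. The derivative of $\rho^{1/2}$ contributes only an imaginary term to the integrand there. Thus the integrand has the form

$$P_1(x,y)\cdot\big(\nabla(\rho y)-y\nabla\rho\big)+\rho\,P_0(x,y),$$

with $P_0$ and $P_1$ fixed and smooth.

Both $\rho$ and $\rho y$ are affine in $p$. By (5.2), admissibility and Lemma 4.1, $y$ and its first two $p$-derivatives are $O(e)$. The integrals of $|\rho|$, $e|\nabla\rho|$ and $|\nabla(\rho y)|$ are uniformly bounded when $\delta$ is small, and so are those of their $p$-derivatives. Hence the Hessians have a bound $c_R$ that is independent of $\varepsilon$.

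*Step 6: The limit.* Apply Proposition 2.1 at the middle of stage 3. For each small $\varepsilon$, it gives a closed orbit $\gamma_\varepsilon$ with

$$\int_{\gamma_\varepsilon}\eta^0_\varepsilon\ne0,\qquad\int_{\gamma_\varepsilon}\lambda^0_\varepsilon\le T,$$

where $T$ is independent of $\varepsilon$.

Let $N'\subset\mathrm{int}\,N$ be a side. The measure $\mu$ is null-homologous in $N'$. So for small $\varepsilon$, the form $d\eta^0_\varepsilon$ has a primitive supported in $N'$, and $\gamma_\varepsilon$ must meet $N'$. It follows that $\gamma_\varepsilon$ contains a point whose distance to $\mathcal C$ tends to zero. The same is trivially true when $\mathcal C=M$.

Parametrize $\gamma_\varepsilon$ by arc length from this point. As $\mathcal C$ is invariant, admissibility gives $|\dot{\mathsf d}|\le c_0(\varepsilon+\mathsf d)$ while $\mathsf d\le e_0$. By Gronwall's inequality, $\mathsf d\to0$ uniformly for time $10T$. By (5.1), the orbit closes within this time. Its direction converges uniformly to $v$, so its length is also bounded below. A subsequence therefore converges to a closed orbit of $v$. This contradiction proves Theorem 1.

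For Theorem 2, suppose that $v$ is geodesible and has no closed orbit. Let $\sigma$ be the signed measure $\lambda\wedge d\lambda$. Its contraction with $v$ is $d\lambda$, so $\sigma$ is invariant. By Lemma 4.1, $d\Lambda_e^0(\sigma)\to d\lambda$ uniformly. Hence $\Lambda^0_e(\sigma)\to\lambda$ uniformly modulo exact forms. Now (4.3) gives

$$\mathrm{lk}(\sigma,\nu)=\int\lambda(v)\,d\nu=1$$

for every invariant probability measure $\nu$. Since $\sigma$ is a difference of positive invariant measures, this contradicts Theorem 1.

For Theorem 3, note that the measure in Theorem 1 has $\mathrm{lk}(\nu,\nu)=0$. A right-handed field has no such measure. $\square$

## 6. An example: Dissipative geodesible fields on the 3-sphere

The following fields lie outside the volume preserving theory. Write points of $S^3$ as $(e^{ix}\cos\varrho,\,e^{iy}\sin\varrho)$ with $0\le\varrho\le\pi/2$. Let $\phi(\varrho)$ equal $\cos^2\varrho$ near the endpoints and be constant on an interior interval $I$. Put

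$$\lambda=\phi\,dx+(1-\phi)\,dy .$$

Let $w$ be any vector field supported in $\{\varrho\in I\}$ with $\lambda(w)=0$. Then $v=\partial_x+\partial_y+w$ obeys $\lambda(v)=1$ and $d\lambda(v,\cdot)=0$, so it is geodesible.

If $w=\partial_\varrho$ along one of the tori, then $v$ is transverse to a separating surface, and it preserves no volume form. If $\phi$ is not monotone, then $\lambda\wedge d\lambda$ takes both signs. Thus transverse tori and signed measures both occur for geodesible fields on $S^3$. Finally, some restriction on the manifold is needed in Theorem 2, since an irrational linear flow on $T^3$ is geodesible.
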